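# The Exact Power of Demand Queries in Submodular Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that integrality gaps of the configuration LP yield unconditional exponential lower bounds for algorithms that use demand queries.

For the Submodular Welfare Problem, the best ratio achievable with demand queries is exactly the integrality gap of the configuration LP, for every number of bidders. One polynomial-time algorithm attains this ratio up to any ε.

For constrained maximization, we answer the questions of Badanidiyuru, Dobzinski and Oren. The optimal ratio under a cardinality or knapsack constraint is 8/9 for monotone submodular functions and 1/2 for non-monotone ones. It is 1−1/e for monotone submodular functions under a matroid constraint, and 1/(d+1) for subadditive functions under d knapsack constraints.

We also improve the communication lower bound for submodular welfare from 1−1/(2e) ≈ 0.816 to 0.782.

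## 1. Introduction

### 1.1 Model

A valuation is a function $v:2^E\to\mathbb R_{\ge0}$ with $v(\emptyset)=0$. Throughout, $\mathcal V$ is one of four classes:

- monotone submodular;
- submodular, not necessarily monotone;
- XOS, meaning maxima of nonnegative additive functions;
- monotone subadditive.

A *demand query* $p\in\mathbb R^E$ returns a set maximizing $v(S)-p(S)$. As in [BDO, NS], ties are broken independently of the valuation: the oracle returns the first maximizer in a fixed order, which may depend on $p$. Value queries are always allowed as well.

Algorithms may be randomized. Ratios are at most 1 and hold in expectation. "Polynomial" allows polynomial dependence on the bit length of the values.

A problem on $m$ items has **threshold** $\rho$ if, for every $\varepsilon>0$:

- ratio $\rho-\varepsilon$ is achievable with polynomially many queries;
- ratio $\rho+\varepsilon$ requires $e^{\Omega(m)}$ queries for infinitely many $m$, regardless of computation time.

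The *multilinear extension* $F(x)$ of $f$ is the expected value of a set containing each $j$ independently with probability $x_j$. The *concave closure* $f^+(x)$ is the maximum of $\mathbb E f(Q)$ over all random sets $Q$ with marginals $x$. The configuration LP for a constraint polytope $P$ is $\max_{x\in P}f^+(x)$.

In the *Submodular Welfare Problem*, we give disjoint bundles to $n$ bidders with monotone submodular valuations $v_i$ and maximize the total value. Its configuration LP is
$$\mathrm{LP}=\max\Big\{\sum_i v_i^+(x_i):\ x\ge 0,\ \sum_i x_{ij}\le1\text{ for every item }j\Big\}.$$
Let $\alpha_n=\inf \mathrm{OPT}/\mathrm{LP}$ over $n$-bidder instances. This sequence is nonincreasing. Let $\alpha$ be its limit.

### 1.2 Previous results

**Welfare.** Dobzinski and Schapira [DS] achieved $1-1/e$ with demand queries. Feige and Vondrák [FV] improved this by a small constant, and achieved $13/17$ for two bidders. They also gave integrality gaps of about $0.782$ in general and $5/6$ for two bidders.

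The best hardness bounds were $1-1/(2e)$ in general and $17/18$ for two bidders. They are due to Dobzinski and Vondrák [DV] and hold for both demand queries and communication.

Feige, Feldman and Talgam-Cohen [FFT] showed by minimax that some oblivious rounding attains the integrality gap. Their argument gives no polynomial-time algorithm, and does not rule out better algorithms that avoid the LP.

**Constrained maximization.** Badanidiyuru, Dobzinski and Oren [BDO] gave the algorithms credited to them in Theorem 2 below. They proved that $1/2$ is optimal for XOS functions under a cardinality constraint. For submodular functions they ruled out only an FPTAS under a knapsack constraint.

They asked for the optimal ratios for monotone and non-monotone submodular functions, for matroid constraints, and for multiple knapsacks. For matroids, the known range was from $1-1/e$ [CCPV] to the bound $1-1/(2e)$ inherited from welfare. In related work, Dütting et al. [DEFK] ruled out a demand-query PTAS for submodular contract design.

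### 1.3 New results

**Theorem 1 (welfare).** Submodular welfare with $n$ bidders has threshold $\alpha_n$. With an unrestricted number of bidders it has threshold $\alpha$. For every fixed $\varepsilon>0$, one polynomial-time demand-query algorithm achieves $(1-\varepsilon)\alpha_n$ for all $n$. The constants $\alpha_n$ and $\alpha$ are computable to any accuracy.

In particular, the two-bidder hardness for demand queries improves from $17/18$ to $5/6$.

**Theorem 2 (constraints).** The following thresholds hold. The lower bounds are new.

| Valuation | Constraint | Threshold | Matching algorithm |
|---|---|---|---|
| Monotone submodular | Cardinality, or one knapsack | $8/9$ | [BDO] |
| Submodular | Cardinality, or one knapsack | $1/2$ | [BDO] |
| Monotone submodular | Matroid, or partition matroid | $1-1/e$ | [CCPV] |
| XOS or subadditive | $d$ knapsacks, $d$ fixed | $1/(d+1)$ | [BDO] |

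More generally, take either submodular class and any class of matroids closed under refinement (defined in Section 3). The threshold then equals the integrality gap of the configuration LP.

Thus demand queries do not improve on value queries under general matroid constraints, although they do for the special cases of cardinality and welfare.

**Theorem 3 (communication).** There is a constant $\beta=0.78198\ldots$ with the following property. For every $\varepsilon>0$ there is an $n$ such that every randomized protocol achieving ratio $\beta+\varepsilon$ for $n$ monotone submodular bidders uses $e^{\Omega(m)}$ bits.

Theorem 1 is an unconditional analogue, for demand queries, of Raghavendra's theorem on constraint satisfaction [R]. Like that theorem, it identifies the optimal ratio and an optimal algorithm without giving a closed form for the ratio. We do not claim that Theorem 3 is tight.

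### 1.4 Method

The demand-query lower bounds all come from one construction. We replace each item by many copies and hide an LP solution as a random set of copies. The value of a set is then an average of values of the original multilinear extension.

Any fixed price vector has nearly the same empirical distribution inside and outside the hidden set. So the price of a set is at least the corresponding average of cheapest prices, up to a small error. Using the hidden set therefore creates almost no extra utility, and a small penalty ensures that it is never demanded.

Cloning items and interpolating between two smooth functions are ideas from value-query lower bounds [MSV, V]. The new ingredients are the comparison at arbitrary prices (Lemma 5) and a penalty compatible with submodularity. The gap instance needs no symmetry.

## 2. The planting theorem

For $S\subseteq E\times[N]$, define its *profile* $\xi(S)\in[0,1]^E$ by
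$$\xi(S)_j=|S\cap(\{j\}\times[N])|/N.$$

**Theorem 4.** Let $f\in\mathcal V$ be a valuation on $E$, let $x\in[0,1]^E$ be rational, and let $\varepsilon>0$. There is $c>0$ such that the following holds for all large $N$ with $Nx$ integral.

There are valuations $v_0$ and $v_T$ in $\mathcal V$ on $E\times[N]$, with one $v_T$ for each set $T$ of profile $x$. They are bounded independently of $N$ and satisfy:

- **(a)** $v_0(S)\le F(\xi(S))+\varepsilon$ for every $S$.
- **(b)** $v_T(T)\ge f^+(x)-\varepsilon$.
- **(c)** For every fixed value or demand query, and uniformly random $T$ of profile $x$, the answers for $v_T$ and $v_0$ differ with probability at most $e^{-cN}$.

In this section, constants may depend on $f,x,\varepsilon$, but not on $N$, $T$ or the query. "With high probability" means with probability $1-e^{-\Omega(N)}$. We use Hoeffding's inequality for sampling without replacement [H].

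### 2.1 Cells and prices

Fix a random vector $Q\in\{0,1\}^E$ with $\mathbb EQ=x$ and $\mathbb Ef(Q)=f^+(x)$. Put $w_{j\sigma}=\Pr[Q_j=\sigma]$ for $\sigma\in\{0,1\}$.

The set $T$ splits the copies of $j$ into two *cells*: $C_{j1}$ inside $T$ and $C_{j0}$ outside $T$. Thus $|C_{j\sigma}|=w_{j\sigma}N$. We discard cells with $w_{j\sigma}=0$. For a set $S$, let
$$z(S)_{j\sigma}=|S\cap C_{j\sigma}|/|C_{j\sigma}|.$$
For any $z$ in the unit cube indexed by cells, define $z^Q,\bar z\in[0,1]^E$ by
$$z^Q_j=z_{j,Q_j},\qquad \bar z=\mathbb E_Q\,z^Q.$$
If $z=z(S)$, then $\bar z=\xi(S)$. Also $z(T)^Q=Q$.

**Lemma 5.** Fix a polynomial $H$ on $[0,1]^E$ and $\tau>0$. For every price vector $p$, with high probability over $T$,
$$\max_S\big[\mathbb E_QH(z(S)^Q)-p(S)\big]\ \le\ \max_S\big[H(\xi(S))-p(S)\big]+\tau .$$
The probability bound is uniform in $p$.

*Proof.* Let $L>0$ bound all $|\partial_jH|$ on the cube. Adding one item changes $H(\xi(S))$ by at most $L/N$ in absolute value. The same holds for $\mathbb E_QH(z(S)^Q)$: one coordinate changes by $1/(w_{j\sigma}N)$, and that coordinate is used with probability $w_{j\sigma}$.

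Clip all prices to $[-L/N,L/N]$. Both before and after clipping, each of the two maxima is attained by a set containing every item whose price was below $-L/N$ and no item whose price was above $L/N$. So clipping shifts both maxima by the same amount. We may therefore assume that $\pi_{jt}:=Np_{(j,t)}$ lies in $[-L,L]$.

Define
$$A_j(\lambda)=\frac1N\sum_{t=1}^N(\lambda-\pi_{jt})^+,\qquad \Gamma_j(y)=\max_{|\lambda|\le L}\big(\lambda y-A_j(\lambda)\big).$$
The function $\Gamma_j$ is $L$-Lipschitz. Moreover, $\Gamma_j(k/N)$ is the total price of the $k$ cheapest copies of $j$. Indeed, that price is at least $\lambda k/N-A_j(\lambda)$ for every $\lambda$, with equality when $\lambda$ separates the $k$ smallest values $\pi_{jt}$ from the rest.

Let $U=\max_S[H(\xi(S))-p(S)]$. Rounding coordinates to multiples of $1/N$ gives
$$H(y)-\sum_j\Gamma_j(y_j)\le U+2L|E|/N\qquad\text{for all }y\in[0,1]^E. \tag{1}$$

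Each cell is a uniformly random subset, of linear size, of the copies of its item. Hence with high probability, for all cells and all $|\lambda|\le L$,
$$\frac1{|C_{j\sigma}|}\sum_{(j,t)\in C_{j\sigma}}(\lambda-\pi_{jt})^+\le A_j(\lambda)+\frac{\tau}{2|E|}. \tag{2}$$
To see this, apply Hoeffding's inequality on a constant-size net of values of $\lambda$. Both sides are 1-Lipschitz in $\lambda$.

Assume (2). For every $S$, writing $z=z(S)$,
$$p(S\cap C_{j\sigma})\ge\frac1N\Big(\lambda|S\cap C_{j\sigma}|-\sum_{(j,t)\in C_{j\sigma}}(\lambda-\pi_{jt})^+\Big)\ge w_{j\sigma}\Big(\lambda z_{j\sigma}-A_j(\lambda)-\frac\tau{2|E|}\Big).$$
Maximize over $\lambda$ separately in each cell and sum. This gives
$$p(S)\ge\mathbb E_Q\sum_j\Gamma_j(z^Q_j)-\tau/2.$$
Now apply (1) at $y=z^Q$ and average over $Q$. For large $N$ the total error is at most $\tau$. ∎

### 2.2 Proof of Theorem 4 for the submodular classes

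We use a standard fact. If a smooth function $g$ has all second partials nonpositive, including the diagonal ones, then $S\mapsto g(z(S))$ is submodular. If its first partials are nonnegative, this set function is monotone. Both statements follow by integrating the derivatives.

**Step 1: make the inequalities strict.** Let $r=|E|$, $Y=\sum_jy_j$ and $\eta=\varepsilon/(2r^2)$. Define
$$H(y)=F(y)+\eta Y(3r-Y).$$
On the cube, $H(0)=0$, $H\ge\eta Y$, and $F\le H\le F+\varepsilon$. All second partials of $H$ are at most $-2\eta$. If $f$ is monotone, all first partials are at least $\eta$.

Set $v_0(S)=H(\xi(S))$. Then $v_0\in\mathcal V$ and (a) holds.

**Step 2: plant and penalize.** Define
$$g_0(z)=H(\bar z),\qquad G(z)=\mathbb E_QH(z^Q),\qquad R(z)=\sum_{j,\sigma}w_{j\sigma}(z_{j\sigma}-\bar z_j)^2 .$$
Choose $\delta\in(0,1)$ with $\delta f^+(x)\le\varepsilon$. For a small $\kappa\in(0,\delta\eta]$, put
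$$W=(1-\delta)G+\delta g_0-\kappa R.$$
Since $R(z)\le\sum w_{j\sigma}z_{j\sigma}^2\le\sum_j\bar z_j\le g_0(z)/\eta$, we have
$$W\ge(1-\delta)G\ge0. \tag{3}$$

All second partials of $G$ are nonpositive. Those of $g_0$ are at most $-2\eta w_{\min}^2$, where $w_{\min}$ is the smallest cell weight. In the monotone case, the first partials of $G$ are nonnegative and those of $g_0$ are at least $\eta w_{\min}$.

So for small enough $\kappa$ there is $\mu>0$ such that:

(∗) Both $g_0$ and $W$ have all second partials at most $-\mu$. In the monotone case, both have all first partials at least $\mu$.

**Step 3: interpolate.** Let $\Delta=W-g_0$. If $R(z)=0$, then $z^Q=\bar z$ almost surely. At such a point $G=g_0$, and
$$\partial_{j\sigma}G=w_{j\sigma}\,\partial_jH(\bar z)=\partial_{j\sigma}g_0.$$
Hence $\Delta$ and $\nabla\Delta$ vanish wherever $R=0$.

Every $z$ is within distance $O(\sqrt{R(z)})$ of such a point of the cube, obtained by replacing each $z_{j\sigma}$ by $\bar z_j$. Taylor's theorem gives
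$$|\Delta|=O(R),\qquad\|\nabla\Delta\|=O(\sqrt R),\qquad\|\nabla R\|=O(\sqrt R). \tag{4}$$

Fix a smooth $\zeta:\mathbb R\to[0,1]$ equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. For a large constant $\Lambda$, define
$$\chi(z)=\zeta\Big(2+\frac{\ln R(z)}\Lambda\Big),\qquad g=(1-\chi)g_0+\chi W,\qquad v_T(S)=g(z(S)),$$
with $\chi=0$ when $R=0$. Thus $\chi=0$ when $R\le e^{-2\Lambda}$, and $\chi=1$ when $R\ge e^{-\Lambda}$.

The first partials of $\chi$ are $O(1/(\Lambda\sqrt R))$ and its second partials are $O(1/(\Lambda R))$, with constants independent of $\Lambda\ge1$. For cell coordinates $a,b$,
$$\partial_ag=(1-\chi)\partial_ag_0+\chi\,\partial_aW+\Delta\,\partial_a\chi,$$
$$\partial_{ab}g=(1-\chi)\partial_{ab}g_0+\chi\,\partial_{ab}W+\partial_a\chi\,\partial_b\Delta+\partial_b\chi\,\partial_a\Delta+\Delta\,\partial_{ab}\chi .$$
By (4), every term containing a derivative of $\chi$ is $O(1/\Lambda)$. For large $\Lambda$, property (∗) shows that $v_T$ is submodular, and monotone if $f$ is. It is nonnegative by (3), and $v_T(\emptyset)=0$.

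**Step 4: property (b).** We have $R(z(T))=\sum_jx_j(1-x_j)$. If this is zero, then $x$ is integral and $v_T(T)=H(x)\ge f^+(x)$. Otherwise take $\Lambda$ large enough that $\chi(z(T))=1$. By (3),
$$v_T(T)\ge(1-\delta)\,\mathbb EH(Q)\ge f^+(x)-\varepsilon.$$

**Step 5: property (c).** For any fixed $S$, Hoeffding's inequality gives $R(z(S))\le e^{-2\Lambda}$ with high probability. Then $\chi(z(S))=0$ and $v_T(S)=v_0(S)$. This handles value queries.

Fix a demand query $p$. Let $S^*$ be its answer for $v_0$, and let $U=v_0(S^*)-p(S^*)$. With high probability, $\chi(z(S^*))=0$ and the conclusion of Lemma 5 holds with $\tau=\kappa e^{-2\Lambda}$. Assume both.

If $\chi(z(S))>0$, then $\kappa R(z(S))>\tau$. Therefore
$$W(z(S))-p(S)\le(1-\delta)(U+\tau)+\delta U-\kappa R(z(S))<U.$$
Also $g_0(z(S))-p(S)\le U$. Taking the convex combination gives $v_T(S)-p(S)<U$.

All other sets have the same utility under $v_T$ and $v_0$. So the maximizers for $v_T$ form a subset of the maximizers for $v_0$, and they include $S^*$. The oracle again returns $S^*$. ∎

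*Precision.* For rational $f$ and $\varepsilon$, there is a constant integer $D$ such that all values of $v_0$ are multiples of $1/(DN^{r+3})$. Round $v_T$ down to this grid. Taking the errors in Step 3 below $\mu/2$ leaves slack $\Omega(N^{-2})$ in the submodularity and monotonicity inequalities, so these survive. Step 5 is unaffected. Thus $O(\log N)$-bit values suffice.

### 2.3 Proof of Theorem 4 for XOS and subadditive valuations

Define
$$v_0(S)=F(\xi(S))+\varepsilon\mathbf 1[S\ne\emptyset],\qquad u_T(S)=\mathbb E_QF(z(S)^Q),\qquad v_T=\max(v_0,u_T).$$
Both $F(\xi(S))$ and $u_T(S)$ have the form $\mathbb Ef(\{j:(j,t_j)\in S\})$ for a random choice of one copy $t_j$ of each item. Both classes contain $\mathbf 1[S\ne\emptyset]$ and are closed under nonnegative combinations and maxima. So $v_0,v_T\in\mathcal V$. Properties (a) and (b) are immediate.

For fixed $S$, Hoeffding's inequality gives $u_T(S)\le v_0(S)$ with high probability. This handles value queries.

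For a demand query $p$, let $U=\max_S[F(\xi(S))-p(S)]$ and $U_0=\max_S[v_0(S)-p(S)]\ge0$. Assume the conclusion of Lemma 5 for $H=F$ and $\tau=\varepsilon/2$, and let $L$ be as in its proof.

Suppose a nonempty $S$ has $u_T(S)-p(S)\ge U_0$. Since $u_T(S)\le L|S|/N$, some item costs at most $L/N$. Including that item in a set attaining $U$ shows that
$$U_0\ge U+\varepsilon-L/N>U+\tau,$$
contradicting Lemma 5. So no such $S$ exists, and $v_0$ and $v_T$ have the same maximizers. ∎

## 3. Constrained maximization

Following [V], the *refinement* of a polytope $P\subseteq[0,1]^E$ is the family
$$P_N=\{S\subseteq E\times[N]:\xi(S)\in P\}.$$

**Theorem 6.** Let $f\in\mathcal V$, and let $P$ be a rational polytope with $\max_Pf^+>0$. Fix any constant
$$\rho>\frac{\max_PF}{\max_Pf^+}.$$
For infinitely many $N$, achieving ratio $\rho$ over $P_N$ for valuations in $\mathcal V$ requires $e^{\Omega(N)}$ queries.

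*Proof.* Apply Theorem 4 at a rational maximizer $x$ of $f^+$ over $P$. Suppose an algorithm makes at most $e^{cN/2}$ queries. Fix its coins, run it on $v_0$, and append a value query for its output. These queries do not depend on $T$.

By (c) and a union bound, with probability $1-o(1)$ they all have the same answers for $v_T$. In that case the algorithm outputs the same set, whose value is at most $\max_PF+\varepsilon$.

Values are bounded. Averaging over the coins and $T$, there is a $T$ on which the expected output value is at most $\max_PF+\varepsilon+o(1)$. But $T$ is feasible and has value at least $\max_Pf^+-\varepsilon$. Take $\varepsilon$ small. ∎

### Proof of Theorem 2

We use the pipage rounding theorem [CCPV, V]: if $f$ is submodular and $P$ is a matroid independence polytope, then $\max_PF$ equals the best value of an independent set.

The algorithms in the table are Theorems 4.1 and 5.1 of [BDO] and the main theorem of [CCPV]. It remains to supply gap instances for Theorem 6. The first two are versions of those in [BDO, Appendix B]. A refinement of a cardinality constraint $|S|\le k$ is again a cardinality constraint.

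**The bound 8/9.** Take the coverage function of the four sets $\{1,2,3\}$, $\{1,4\}$, $\{2,5\}$, $\{3,6\}$, with $k=2$. Any two sets cover four points. Choosing the first set or the other three, each with probability $1/2$, has expected size 2 and value $9/2$. The ratio is $8/9$.

**The bound 1/2.** On $E=\{a\}\cup[M]$, let $f(S)=1$ if $a\in S$, and $f(S)=|S|/k$ otherwise. This is submodular, and sets of size at most $k$ have value at most 1.

Choose $[M]$ with probability $(k-1)/M$ and $\{a\}$ otherwise. The expected size is at most $k$. The expected value is $2-1/k-(k-1)/M$, which tends to 2 for $M\gg k\gg1$.

**The bound 1−1/e.** Let $E=[d]$, $f(S)=\mathbf 1[S\neq\emptyset]$ and $P=[0,1/d]^d$. Then $P_N$ is a partition matroid. We have $\max_Pf^+=1$ and $\max_PF=1-(1-1/d)^d$. Let $d\to\infty$.

For fixed $d$, this also gives hardness $1-(1-1/d)^d$ for monotone submodular functions under $d$ knapsacks.

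**The bound 1/(d+1).** Let $E$ consist of an item $a$ and disjoint groups $E_1,\dots,E_d$ of size $M$. Take the XOS function and polytope
$$f(S)=\max\Big(\mathbf 1[a\in S],\ \max_i\frac{|S\cap E_i|}{k}\Big),\qquad P=\{y\in[0,1]^E:y(E_i)\le k\ \text{for all } i\}.$$
Under independent rounding of $y\in P$, each $|S\cap E_i|$ has mean and variance at most $k$. Hence $\max_PF\le1+d/\sqrt k$.

Choosing each $E_i$ with probability $k/M$, and $\{a\}$ otherwise, shows that $\max_Pf^+\ge d+1-dk/M$. Again let $M\gg k\gg1$.

Here $P_N$ is also a partition matroid. So polynomially many queries give no constant ratio for XOS functions under partition matroids.

**General matroid classes.** A class $\mathcal C$ is *closed under refinement* if it contains every $P_N$ whenever it contains the matroid with polytope $P$. Examples are uniform, partition, laminar and all matroids.

Let $\gamma=\inf\mathrm{OPT}/\max_Pf^+$ over $\mathcal C$ and the chosen submodular class. Theorem 6 and pipage rounding give hardness above $\gamma$.

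For the algorithm, first solve the configuration LP. Its dual is
$$\min\{u+w:\ p\ge0,\ \ u\ge f(S)-p(S)\ \ \forall S,\ \ w\ge p(I)\ \ \forall\text{ independent }I\}.$$
The oracles for $f$ and the greedy algorithm separate these constraints. The ellipsoid method therefore yields an optimal distribution $\mathcal D$ with marginals in $P$.

Now use the minimax argument of [FFT]. Every valuation $v$ in the class satisfies $\max_Iv(I)\ge\gamma\,\mathbb E_{\mathcal D}v$. The valuations in the class with $\sum_Sv(S)=1$ form a polytope. By minimax, there is one distribution over independent sets $I$ with $\mathbb Ev(I)\ge\gamma\,\mathbb E_{\mathcal D}v$ for all $v$ in the class.

Given the matroid, this distribution can be computed without further queries to $f$, though not necessarily in polynomial time. Sampling from it achieves ratio $\gamma$. ∎

## 4. Submodular welfare: proof of Theorem 1

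### 4.1 Lower bound

Take any instance $f_1,\dots,f_n$ on items $E$, with a rational optimal LP solution $x_1,\dots,x_n$. Apply Theorem 4 to each pair $(f_i,x_i)$ on the common item set $E\times[N]$.

For each $j$, randomly divide its copies so that bidder $i$ receives $x_{ij}N$ of them, leaving any remainder unassigned. The resulting sets $T_i$ are disjoint, and each is uniform among sets of profile $x_i$. Give bidder $i$ her valuation $v_{i,T_i}$. By (b), the optimum is at least $\mathrm{LP}(f)-n\varepsilon$.

Under the valuations $v_{i,0}$, every allocation $(S_i)$ has welfare at most
$$\sum_iF_i(\xi(S_i))+n\varepsilon\le\mathrm{OPT}(f)+n\varepsilon.$$
Indeed, the sum is the expected welfare of assigning each original item $j$ independently, to bidder $i$ with probability $\xi(S_i)_j$.

The union bound in the proof of Theorem 6 uses only the marginal distribution of each $T_i$, so it applies unchanged. Beating $\mathrm{OPT}(f)/\mathrm{LP}(f)$ by a constant therefore requires $e^{\Omega(m)}$ queries. Choose the base instance with ratio close to $\alpha_n$, or to $\alpha$.

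For completeness, here is the example of [FV] showing $\alpha_2\le5/6$. Arrange four items in a $2\times2$ grid. Both bidders value singletons at 1, diagonals at $5/3$, and sets of three or more items at 2. Bidder 1 values rows at 2 and columns at $4/3$, and bidder 2 does the reverse. Then $\mathrm{OPT}=10/3$ and $\mathrm{LP}=4$.

### 4.2 An optimal polynomial-time algorithm

We compress the instance to constantly many bidders and items while nearly preserving its LP value. This is in the spirit of Raghavendra and Steurer's rounding of constraint satisfaction problems [RS].

Let $1/\varepsilon\ge4$ be an integer. Put
$$K=\varepsilon^{-3},\qquad K'=(1+\varepsilon)K,\qquad B=\min(n,\,2K^2/\varepsilon).$$

1. Solve the configuration LP with demand queries (see [NS, FV]). Let $\mathcal D_i$ be bidder $i$'s distribution over bundles.
2. Independently sample $S_i^1,\dots,S_i^K$ from each $\mathcal D_i$. Say that $(i,r)$ *requests* the items of $S_i^r$.
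3. Assign bidders to buckets by a map $h:[n]\to[B]$. Use the identity if $B=n$, and a uniformly random map otherwise.
4. Discard every item that has more than $K'$ requests, or is requested by two different bidders in the same bucket.
5. Give each remaining item $j$ the *type* $\{(h(i),r):j\in S_i^r\}$.
6. Try every assignment of types to buckets. An item assigned to a bucket goes to its unique requester in that bucket, if there is one. Return the best allocation found.

Types belong to $\mathcal T=\{t\subseteq[B]\times[K]:|t|\le K'\}$, whose size is bounded in terms of $\varepsilon$ alone. So the algorithm runs in polynomial time.

**Discarding loses little.** Condition on $S_i^r$ and fix $j\in S_i^r$. The number of other requests for $j$ is a sum of independent Bernoulli variables with mean at most $K$. By Chebyshev's inequality, it is at least $K'$ with probability at most $K/(\varepsilon K)^2=\varepsilon$.

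If $j$ has at most $K'\le2K$ requests, a bucket collision has probability at most $\varepsilon$. So $j$ survives with conditional probability at least $1-2\varepsilon$.

Order $S_i^r$ and give each item its marginal value in that order. These weights are nonnegative and sum to $v_i(S_i^r)$. By submodularity, every subset is worth at least its weight. Writing $M'$ for the set of surviving items, we get
$$\mathbb E\,v_i(S_i^r\cap M')\ge(1-2\varepsilon)\,\mathbb E\,v_i(S_i^r). \tag{5}$$

**The compressed instance.** Let $U_i=M'\cap\bigcup_rS_i^r$. For $Z\subseteq\mathcal T$, let $M'(Z)$ be the surviving items with type in $Z$. Define
$$V_b(Z)=\sum_{i:h(i)=b}v_i\big(U_i\cap M'(Z)\big).$$
Each $V_b$ is monotone submodular. The sets $U_i$ within a bucket are disjoint. So Step 6 finds an allocation of welfare exactly $\mathrm{OPT}(V)$, the optimum of this $B$-bidder instance on the item set $\mathcal T$.

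Let $Z_b^r=\{t\in\mathcal T:(b,r)\in t\}$. Giving bucket $b$ each bundle $Z_b^r$ with weight $1/K'$ is LP-feasible, because $K\le K'$ and $|t|\le K'$. Its value is
$$\operatorname{val}(V):=\frac1{K'}\sum_{b,r}V_b(Z_b^r)\ \ge\ \frac1{K'}\sum_{i,r}v_i(S_i^r\cap M').$$
By (5),
$$\mathbb E\operatorname{val}(V)\ge\frac{1-2\varepsilon}{1+\varepsilon}\,\mathrm{LP}\ge(1-3\varepsilon)\,\mathrm{LP}.$$

Let $\hat\alpha$ be the minimum of $\mathrm{OPT}(V)$ over all monotone submodular profiles $(V_1,\dots,V_B)$ on $\mathcal T$ with $\operatorname{val}(V)=1$. Then $\hat\alpha\ge\alpha_B\ge\alpha_n$. The algorithm's expected welfare is at least
$$(1-3\varepsilon)\,\hat\alpha\,\mathrm{LP}\ge(1-3\varepsilon)\,\alpha_n\,\mathrm{OPT}.$$

**Computability.** The left side is at most $\mathrm{OPT}$ on every instance, so
$$(1-3\varepsilon)\hat\alpha\le\alpha_n\le\hat\alpha.$$
The number $\hat\alpha$ is the value of an explicit finite linear program in the values $V_b(Z)$ and an upper bound on all allocations' welfare. It is the same for all $n\ge2K^2/\varepsilon$, so it also approximates $\alpha$. Rescaling $\varepsilon$ completes the proof. ∎

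## 5. Communication: proof of Theorem 3

We use the blackboard model and reduce from promise set disjointness. There, $n$ players hold sets $X_1,\dots,X_n\subseteq[L]$ that are either pairwise disjoint or have a common element. Distinguishing the cases with bounded error takes $\Omega(L/n^4)$ bits [AMS].

Our valuations imitate the product functions $1-\prod_\ell(1-t_\ell)$ used in [FV, DV], where $t_\ell$ is the fraction received of a desired set. The difficulty is that each bidder has exponentially many desired sets, and their overlaps break submodularity. We repair this with a correction that has negligible value but substantial second derivatives on the overlaps.

Fix a small $\delta>0$, then a large $n$, then a large multiple $m$ of $n$. Put
$$k=m/n,\qquad s_0=1+\ln(1/\delta),\qquad q=\lceil2(s_0+1)/\delta\rceil.$$
In Sections 5.1–5.3, constants in $O(\cdot)$ depend only on $\delta$.

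### 5.1 The set system

There are $L=e^{\Omega(m)}$ partitions $(T_1^\ell,\dots,T_n^\ell)$ of $[m]$ into sets of size $k$ with the following properties, for sets taken from distinct partitions.

- **(P1)** Any two intersect in at most $2k/n$ items.
- **(P2)** Any $r\le qn$ of them cover at most $k\big(n(1-e^{-r/n})+2\big)$ items.

To see this, choose the partitions independently and uniformly. The expected intersection size is $k/n$. The expected union size is
$$m\big(1-(1-1/n)^r\big)\le m(1-e^{-r/n})+k.$$
Expose the sets one at a time and apply Hoeffding's inequality. Each condition fails with probability at most $e^{-c'm}$, where $c'>0$ depends on $n$ and $q$. There are at most $2(nL+1)^{qn}$ conditions. A union bound allows $L=\lfloor e^{cm}\rfloor$ for small $c>0$.

### 5.2 The valuations

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to 0 on $(-\infty,\delta]$ and to 1 on $[2\delta,\infty)$. Define $\varphi$ on $[0,1]$ by
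$$\varphi(0)=0,\qquad\frac1{\varphi'(t)}=1-(1-\delta)\int_0^t\chi(u-\delta)\,du.$$
Then $\varphi(t)=t$ for $t\le2\delta$, and
$$1\le\varphi'\le1/\delta,\qquad0\le\varphi''\le(1-\delta)(\varphi')^2.$$
Also $1-t\le1/\varphi'(t)\le1-t+4\delta$. Hence
$$\varphi(t)\le-\ln(1-t),\qquad\varphi(1)\ge\ln\frac1{4\delta}. \tag{6}$$
Put $\psi(t)=\varphi(t)-t$ and $A=\max\varphi''$.

Fix bidder $i$. All indices $\ell,\ell'$ below range over $X_i$. For $y\in[0,1]^m$, write
$$s=\frac{y([m])}k,\qquad t_\ell=\frac{y(T_i^\ell)}k,\qquad t_{\ell\ell'}=\frac{y(T_i^\ell\cap T_i^{\ell'})}k\le\frac2n\quad(\ell\ne\ell').$$
Define
$$\Phi(y)=s+\sum_\ell\psi(t_\ell)-A\sum_{\ell<\ell'}\chi(t_\ell)\chi(t_{\ell'})\,t_{\ell\ell'}^2 .$$
Let $\mathcal R=\{y:s\le s_0+1\}$, and set
$$v_i(S)=\begin{cases}\min\big(1-e^{-\Phi(\mathbf 1_S)},\ 1-\delta\big)&\text{if }\mathbf 1_S\in\mathcal R,\\ 1-\delta&\text{otherwise.}\end{cases}$$

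**Lemma 7.** For large $n$, the valuation $v_i$ is monotone submodular. Moreover, $v_i(T_i^\ell)\ge1-5\delta$ for every $\ell\in X_i$.

*Proof.* Call $\ell$ *active* if $t_\ell\ge\delta$. On $\mathcal R$, fewer than $q$ indices are active. Otherwise (P1) would give $s\ge q\delta-q^2/n>s_0+1$.

Terms of $\Phi$ involving an inactive index vanish in a neighborhood of the point. So only $O(1)$ terms matter, and the last sum in $\Phi$ is $O(1/n^2)$.

Write $D_j=k\,\partial/\partial y_j$. For items $j,j'$, let $J=\{\ell:j,j'\in T_i^\ell\}$. On $\mathcal R$,
$$D_j\Phi=1+\sum_{\ell:\,j\in T_i^\ell}\psi'(t_\ell)+O(1/n),$$
$$D_jD_{j'}\Phi=\sum_{\ell\in J}\varphi''(t_\ell)-2A\sum_{\ell<\ell'\in J}\chi(t_\ell)\chi(t_{\ell'})+O(1/n).$$
Every omitted term retains a factor $t_{\ell\ell'}\le2/n$. In particular, $D_j\Phi\ge1-O(1/n)>0$.

Let $a$ be the number of $\ell\in J$ with $t_\ell>2\delta$.

- If $a\ne1$, then $D_jD_{j'}\Phi\le Aa-Aa(a-1)+O(1/n)\le O(1/n)$.
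- If $a=1$, with index $\ell$, then $D_jD_{j'}\Phi\le(1-\delta)\varphi'(t_\ell)^2+O(1/n)$. Both $D_j\Phi$ and $D_{j'}\Phi$ are at least $\varphi'(t_\ell)-O(1/n)$.

In both cases $D_jD_{j'}\Phi\le D_j\Phi\cdot D_{j'}\Phi$ for large $n$. So $1-e^{-\Phi}$ has nonnegative first partials and nonpositive second partials on $\mathcal R$. Truncation at $1-\delta$ preserves the resulting monotonicity and submodularity inequalities.

Since $\Phi\ge s-1$ on $\mathcal R$, we have $v_i(S)=1-\delta$ whenever $|S|\ge s_0k$. Thus any four sets $S$, $S+j$, $S+j'$, $S+j+j'$ either all lie in $\mathcal R$ or all have value $1-\delta$. This proves monotonicity and submodularity everywhere.

Finally, $\Phi(\mathbf 1_{T_i^\ell})\ge\varphi(1)-O(1/n^2)$. The last claim follows from (6). ∎

If the sets $X_i$ share an index $\ell$, partition $\ell$ therefore has welfare at least $(1-5\delta)n$.

### 5.3 The disjoint case

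Put $\theta=1/4$ and $c_0=1-\theta+\theta\ln\theta$. Define
$$h(t)=\int_0^t\min\Big(1,\frac\theta{1-u}\Big)du,\qquad \beta=c_0+\int_0^1\frac{h(t)}t\,dt.$$
We have $h(t)=-\theta\ln(1-t)$ for $t\le1-\theta$, and $h(t)=t-c_0$ for $t\ge1-\theta$. Using $\operatorname{Li}_2(3/4)=\sum_{r\ge1}(3/4)^r/r^2=0.978469\ldots$, we get
$$\beta=c_0\Big(1+\ln\frac34\Big)+\frac{1+\operatorname{Li}_2(3/4)}4=0.781985\ldots$$

**Lemma 8.** If the $X_i$ are pairwise disjoint, every allocation has welfare at most $\beta n+O(1)$.

*Proof.* We first show that for $z\ge0$ and any finite list of $t_a\in[0,1]$,
$$1-e^{-z}\prod_a(1-t_a)\le c_0+\theta z+\sum_ah(t_a). \tag{7}$$
If all $t_a\le1-\theta$, this is the tangent inequality $1-e^{-u}\le c_0+\theta u$ at $u=z-\sum_a\ln(1-t_a)$. If, say, $t_1>1-\theta$, the left side is at most $t_1+\theta(z+\sum_{a\ne1}t_a)$. Then (7) follows from $t_1=c_0+h(t_1)$ and $h(t)\ge\theta t$.

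Now take an allocation $(S_i)$. By deleting items without changing any value, we may assume that every $\mathbf 1_{S_i}$ lies in $\mathcal R$.

For each active index $\ell$ of bidder $i$, form a *piece*: the items of $S_i\cap T_i^\ell$ that lie in none of her other active sets. Let $b_{i\ell}$ be its size divided by $k$. By (P1), $b_{i\ell}=t_\ell-O(1/n)$. Put $z_i=|S_i|/k-\sum_\ell b_{i\ell}\ge0$. Then
$$\Phi(\mathbf 1_{S_i})\le z_i+\sum_\ell\varphi(b_{i\ell})+O(1/n).$$
By (6) and (7),
$$v_i(S_i)\le c_0+\theta z_i+\sum_\ell h(b_{i\ell})+O(1/n). \tag{8}$$

There are at most $qn$ pieces, and they are pairwise disjoint. Since the $X_i$ are disjoint, the pieces lie in sets from distinct partitions. For $\lambda\in(0,1)$, apply (P2) to the pieces with $b_{i\ell}>\lambda$:
$$\sum_{i,\ell}(b_{i\ell}-\lambda)^+\le\max_{r\ge0}\big[n(1-e^{-r/n})-\lambda r\big]+2=n(1-\lambda+\lambda\ln\lambda)+2. \tag{9}$$

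We use two identities:
$$1-\lambda+\lambda\ln\lambda=\int_0^1\frac{(t-\lambda)^+}t\,dt,\qquad h(t)-\theta t=\int_0^{1-\theta}(t-\lambda)^+\frac{\theta\,d\lambda}{(1-\lambda)^2}.$$
Integrating (9) against $\theta(1-\lambda)^{-2}d\lambda$ on $[0,1-\theta]$ gives
$$\sum_{i,\ell}\big(h(b_{i\ell})-\theta b_{i\ell}\big)\le n\int_0^1\frac{h(t)}t\,dt-\theta n+2.$$
Finally, $\sum_i(z_i+\sum_\ell b_{i\ell})\le m/k=n$. Summing (8) over the bidders proves the lemma. ∎

### 5.4 The reduction

Suppose a protocol achieves ratio $\beta+\varepsilon\le1$. Take $\delta=\varepsilon/20$ and $n$ large.

In the disjoint case, its welfare is always at most $(\beta+\varepsilon/4)n$. In the intersecting case, its expected welfare is at least $(\beta+3\varepsilon/4)n$. Welfare never exceeds $n$, so in that case it is at least $(\beta+\varepsilon/2)n$ with probability at least $\varepsilon/4$.

Run the protocol $O(1/\varepsilon)$ times. After each run, every bidder announces her value to within $\varepsilon/10$. This decides promise disjointness with bounded error. Since $L=e^{\Omega(m)}$ and $n$ is constant, the protocol uses $e^{\Omega(m)}$ bits. ∎

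## 6. Open questions

The numerical values of $\alpha_2$ and $\alpha$ remain unknown. By Theorem 1, determining them is now purely a question about integrality gaps. It is also open whether general polynomial-communication protocols can beat $\alpha_n$.
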